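\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\dd}{\boldsymbol{\delta}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{Prime points on $\SL_n(\Z)$: the coefficients of a form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a generalized von Neumann inequality for norm balls in $\SL_n(\Z)$. From it we deduce the conjectures of Bourgain--Gamburd--Sarnak and Nevo--Sarnak on simultaneous prime values for the coefficients of a nonsingular form in sufficiently many variables, an asymptotic formula for positive definite matrices with prime entries and given determinant, and a theorem of Chowla type.
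\end{abstract}

\maketitle

\section{Introduction}

The affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS} finds points in an orbit of a linear group at which a given polynomial has boundedly many prime factors. Being a sieve, it does not reach primes. The techniques that do reach primes in many variables, the circle method and the theory of uniformity norms, belong to the additive group. In this paper we transfer one of them, the generalized von Neumann inequality, to $\SL_n(\Z)$ and use it to make large systems of nonlinear polynomials simultaneously prime.

Let $f_1,\dots,f_t$ be distinct irreducible integral polynomials on $\SL_n$. It is conjectured in \cite{BGS} that, barring congruence obstructions, the $\gamma\in\SL_n(\Z)$ for which all $f_j(\gamma)$ are prime are Zariski dense. (A \emph{prime value} is always allowed to have either sign.) Fix a norm $\|\cdot\|$ on $\R^{n\times n}$ and put
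$$\cN(Y)=\#\{\gamma\in\SL_n(\Z):\|\gamma\|\le Y\},$$
which is asymptotic to a positive multiple of $Y^{n^2-n}$, see \cite[\S1]{NS}. Nevo and Sarnak \cite[(1.4)]{NS} conjecture more precisely that the number of such $\gamma$ with $\|\gamma\|\le Y$ is asymptotic to a product of local densities times $\cN(Y)(\log Y)^{-t}$.

They proved an upper bound of this order, and a matching lower bound for the $\gamma$ at which $f=f_1\cdots f_t$ has $O(tn^3\deg f)$ prime factors. For genuine primes they showed that matrices with prime entries are Zariski dense in $\det=D$ if $n\ge3$ and $D\neq0$ is divisible by $2^{n-1}$. Horesh and Nevo \cite{HN} obtained similar results for other hypersurfaces. These arguments apply Vinogradov's theorem to an equation that is linear in a group of coordinates, and they do not give the expected order of magnitude. On the additive group, asymptotic formulae are known for linear systems \cite{GT} and for various nonlinear polynomials and systems \cite{AW,DS,GS,KW}.

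Our applications fall under three headings.

\subsection{Forms with prime coefficients}
Let $F\in\Z[x_1,\dots,x_n]$ be a nonsingular form of degree $d\ge2$. For a matrix $\gamma$ with rows $\gamma_1,\dots,\gamma_n$ write
$$F(x_1\gamma_1+\dots+x_n\gamma_n)=\sum_{\alpha}f_\alpha(\gamma)x^\alpha ,$$
where $\alpha$ runs over the $t=\binom{n+d-1}{d}$ multi-indices of degree $d$. Thus the $f_\alpha(\gamma)$ are the coefficients of a general form equivalent to $F$. Our main theorem proves both conjectures for this system when
$$n\ge n_0(d):=\tfrac12\bigl(5^{2^d}-1\bigr).$$

\begin{theorem}\label{thm1}
Let $n\ge n_0(d)$, and let $a_\alpha$ be non-zero integers. The number of $\gamma\in\SL_n(\Z)$ with $\|\gamma\|\le Y$ such that $f_\alpha(\gamma)/a_\alpha$ is prime for every $\alpha$ equals
$$(\mathfrak S+o(1))\frac{\cN(Y)}{(d\log Y)^t}\qquad(Y\to\infty),$$
where $\mathfrak S$ is the absolutely convergent product
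$$\mathfrak S=\prod_p\Bigl(1-\frac1p\Bigr)^{-t}{\rm meas}\{g\in\SL_n(\Z_p): f_\alpha(g)\in a_\alpha\Z_p^\times\text{ for all }\alpha\},$$
formed with Haar probability measures. If none of the local sets is empty, then $\mathfrak S>0$ and these $\gamma$ are Zariski dense in $\SL_n$.
\end{theorem}

For $d\ge3$ there are more prime conditions than there are entries in $\gamma$. The basic case is $a_\alpha=1$. If $F$ has no vanishing coefficient, we may also take $F=\sum a_\alpha x^\alpha$, and then $g=1$ lies in every local set. Such a form is therefore equivalent to infinitely many forms $\sum p_\alpha a_\alpha x^\alpha$ with all $p_\alpha$ prime. The value of $n_0(d)$ is surely far from the truth, and we claim nothing about thin subgroups.

\subsection{Symmetric prime matrices}
For $d=2$ the theorem counts bases of a lattice whose Gram matrix has prime entries. Summing over classes gives the following.

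\begin{theorem}\label{thm2}
Let $n\ge312$ and $D\in\mathbb N$. The number of positive definite symmetric $n\times n$ matrices of determinant $D$ whose entries are prime and at most $X$ in absolute value equals
$$(c_{n,D}+o(1))\frac{X^{n(n-1)/2}}{(\log X)^{n(n+1)/2}}\qquad(X\to\infty),$$
where $c_{n,D}>0$ if and only if $2^{n-1}\mid D$.
\end{theorem}

This is an equation of degree $n$ in about $n^2/2$ primes, whereas the general theory of \cite{CM} needs at least exponentially many variables in terms of the degree. The entries of a row occur quadratically, so the method of \cite{NS} does not apply either.

\subsection{Sign patterns}
Let $\lambda$ be the Liouville function, extended by $\lambda(-N)=\lambda(N)$ and $\lambda(0)=0$. The next result shows that all $2^t$ sign patterns of $(\lambda(f_\alpha(\gamma)))_\alpha$ occur with the same frequency.

\begin{theorem}\label{thm3}
Let $n\ge n_0(d)$, and let $I$ be a non-empty set of multi-indices of degree $d$. Then for every $A>0$,
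$$\sum_{\gamma\in\SL_n(\Z),\ \|\gamma\|\le Y}\ \prod_{\alpha\in I}\lambda(f_\alpha(\gamma))\ll_A\frac{\cN(Y)}{(\log Y)^A}.$$
\end{theorem}

Throughout, $c$ and $C$ denote small and large positive constants that may change from line to line. They and all implied constants may depend on $n$, $F$, the $a_\alpha$ and the norm. We write $|\cdot|$ for the maximum norm, $|\cdot|_2$ for the Euclidean norm and $\E$ for an average. A \emph{character} $\chi$ is a function $e(\text{real linear form})$, where $e(\theta)=e^{2\pi i\theta}$. We always assume that $Y$ is large.

\section{A von Neumann inequality for $\SL_n(\Z)$}

Let $\Gamma_n(Y)=\{\gamma\in\SL_n(\Z):|\gamma|\le Y\}$, so that $\#\Gamma_n(Y)\asymp Y^{n^2-n}$. Put
$$l_0=0,\qquad l_1=2,\qquad l_{j+1}=2l_j(l_j+1)\quad(j\ge1).$$
Then $2l_{j+1}+1=(2l_j+1)^2$, and so $n_0(d)=l_{d+1}$. The $j$-th \emph{block} of a matrix consists of the rows with index in $(l_{j-1},l_j]$. A \emph{$j$-cylinder} is a function of a matrix that is bounded by $1$ in absolute value and does not depend on the $j$-th block. For $s\ge1$, $l=l_s$ and a function $G$ on $\{y\in\Z^{l\times n}:|y|\le Y\}$ define
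$$\|G\|_\square=\sup\bigl|\E_{|y|\le Y}\,G(y)\chi(y)\phi_1(y)\cdots\phi_s(y)\bigr|,$$
the supremum being over all characters $\chi$ and $j$-cylinders $\phi_j$. For $s\ge2$ this is the cut norm from the theory of quasirandom hypergraphs, cf.\ \cite{Go}.

\begin{theorem}\label{thm4}
Let $s\ge1$, $l=l_s$, $n\ge l_{s+1}$, and let $y$ denote the first $l$ rows of $\gamma$. If $|G|\le1$ and $\Phi_j$ is a $j$-cylinder on $\Z^{n\times n}$ for $1\le j\le s$, then
$$\E_{\gamma\in\Gamma_n(Y)}\,G(y)\Phi_1(\gamma)\cdots\Phi_s(\gamma)\ll\bigl(\|G\|_\square+Y^{-1}\bigr)^c .$$
\end{theorem}

\textbf{Remarks:} (1) The set $\Gamma_n(Y)$ has density about $Y^{-n}$ in its box, but the norm on the right does not involve the determinant.

(2) The approach to sparse sets in \cite{GT} would require an asymptotic formula for $2^s$ simultaneous determinant equations. Instead we use the cube measures of Host and Kra \cite{HK}, which have mass one by construction. We only need to know that they are non-degenerate, and this is inherited by $\SL_n$ from $\SL_l$.\\

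The proof occupies the next two sections. Here we prepare the cube measures. Let $\nu$ be a probability measure on a finite set $\Omega_0\times\dots\times\Omega_s$ with coordinates $z_0,\dots,z_s$. Put $\nu^{[0]}=\nu$. For $1\le j\le s$ replace $z_j$ by two copies that are independent conditionally on the collection $w$ of all other current coordinates:
\begin{equation}\label{cube}
\nu^{[j]}(z_j^0,z_j^1,w)=\frac{\nu^{[j-1]}(z_j^0,w)\,\nu^{[j-1]}(z_j^1,w)}{\nu^{[j-1]}(w)}.
\end{equation}
For $\omega\in\{0,1\}^s$ write $z^\omega=(z_1^{\omega_1},\dots,z_s^{\omega_s})$. Under $\nu^{[s]}$ each $(z_0,z^\omega)$ has law $\nu$. The construction can be performed separately on each fibre of $z_0$. It takes the uniform measure on the whole product to the uniform measure, and it commutes with direct products of measures, $\Omega_j$ being replaced by $\Omega_j\times\Omega_j'$.

\begin{lemma}\label{lem1}
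{\rm (a)} If $\Psi$ is real, $|\Phi_j|\le1$, and $\Phi_j$ does not depend on $z_j$, then
$$|\E_\nu\Psi\Phi_1\cdots\Phi_s|^{2^s}\le\E_{\nu^{[s]}}\prod_\omega\Psi(z_0,z^\omega).$$
In particular, the right hand side is non-negative.\\
{\rm (b)} If $\nu\le K\tilde\nu$ for a probability measure $\tilde\nu$ and some $K\ge1$, then $\nu^{[s]}(E)\ll K^C\tilde\nu^{[s]}(E)+K^{-1}$ for every set $E$.
\end{lemma}

\textbf{Proof.} (a) For $j=1,\dots,s$ in turn, condition on all current coordinates except $z_j$, bound the copies of $\Phi_j$ by $1$ and apply the Cauchy--Schwarz inequality.

(b) Suppose that $\nu^{[j-1]}(E)\le K_1\tilde\nu^{[j-1]}(E)+\eta$ for all $E$. With respect to $\nu^{[j-1]}$, the set where $\nu^{[j-1]}(z_j,w)>2K_1\tilde\nu^{[j-1]}(z_j,w)$ has measure at most $2\eta$, and the set where $\nu^{[j-1]}(w)<\eta\tilde\nu^{[j-1]}(w)$ has measure at most $\eta$. Discarding these sets in \eqref{cube} gives
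$$\nu^{[j]}(E)\le4K_1^2\eta^{-1}\tilde\nu^{[j]}(E)+5\eta$$
for all $E$. Start with $K_1=K$, $\eta=1/K$ and iterate.

\section{Lattices}

In this section $l=l_s$, $n\ge l_{s+1}$, $m=2l$ and $k=n-l$. For a positive integer $K$ put
$$U=KY^{k/l},\qquad Z=nUY,\qquad\text{so that}\qquad U\ge Y^{m+1},\quad (UY)^l\ge Y^n.$$
For an integral matrix $x$ with $n$ columns, let $L(x)$ be the lattice of integral vectors in its row space, and $x^\perp$ the lattice of integral column vectors annihilated by $x$. These two lattices have the same covolume. For a real matrix $\xi$ put $\vol(\xi)=\det(\xi\xi^\top)^{1/2}$.

Write $\gamma=\binom yx$ with $x\in\Z^{k\times n}$. We call $x$ \emph{good} if every coset of $L(x)$ in $\Z^n$ contains at most $K$ vectors $v$ with $|v|\le Y$, and $x^\perp$ has a basis with entries bounded by $U$.

\begin{lemma}\label{lem2}
The proportion of $\gamma\in\Gamma_n(Y)$ for which $x$ is not good is $O(K^{-c})$.
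\end{lemma}

\textbf{Proof.} Consider Haar measure on $\{g\in\SL_n(\R):|g|_2\ll Y\}$, and write the last $n-1$ rows of $g$ as $Y\xi$. Integrating out the first row leaves a measure $\ll Y^{n^2-n}d\xi/\vol(\xi)$. Let $r_n,\dots,r_2\ll1$ be the Gram--Schmidt lengths of the rows of $\xi$, beginning with the last row. Then $\vol(\xi)=r_2\cdots r_n$, and the induced measure is
$$\ll Y^{n^2-n}\prod_{j=2}^n r_j^{j-2}\,dr_j.$$
Hence the conditions $r_n\le\eta$ and $\vol(\xi)\le\eta$ define sets of measure $O(\eta^{n-1}Y^{n^2-n})$ and $O(\eta Y^{n^2-n})$, respectively.

The translates $\gamma\mathcal O$ of a small fixed neighbourhood $\mathcal O$ of the identity are disjoint, so we may bound numbers of lattice points by volumes. Let $0<\varepsilon\le1$. Suppose first that $|bx|\le\varepsilon Y$ for some $0\ne b\in\Z^k$. Then $|(0,b)g|\ll\varepsilon Y$ for $g\in\gamma\mathcal O$. By left invariance under ${\rm SO}(n)$, this condition has the same measure as $r_n\ll\varepsilon/|b|$. Since $k\le n-2$, the proportion of such $\gamma$ is $\ll\sum_b(\varepsilon/|b|)^{n-1}\ll\varepsilon$.

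Suppose next that $x^\perp$ contains a non-zero vector of size at most $R=\varepsilon Y^{k/l}$. It equals $\gamma^{-1}\binom b0$ with $b\in\Z^l$ and $0<|b|\ll RY$. The first column of $g^{-1}$ has length $Y^{n-1}\vol(\xi)$. Thus in the same way the proportion of such $\gamma$ is
$$\ll\sum_{0<|b|\ll RY}\frac{R}{|b|Y^{n-1}}\ll\frac{(RY)^l}{Y^n}\le\varepsilon .$$

For the remaining $\gamma$, a coset of $L(x)$ contains $O(\varepsilon^{-k})$ vectors of size at most $Y$. Moreover $x^\perp$ has covolume $O(Y^k)$, so by Minkowski's second theorem it has a basis of size $O(\varepsilon^{1-l}Y^{k/l})$. We may assume that $K$ is large, and take $\varepsilon=K^{-1/n}$.\\

Let $\cX$ be the set of good $x$ occurring in $\Gamma_n(Y)$. For $x\in\cX$ choose $u=u(x)\in\Z^{n\times l}$ with $|u|\le U$ whose columns form a basis of $x^\perp$. The map $v\mapsto vu$ identifies $\Z^n/L(x)$ with $\Z^l$. After changing the sign of a column if necessary, we therefore have
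$$\det\binom yx=\det(yu)\qquad\text{for all }y\in\Z^{l\times n}.$$
Since $u$ determines $L(x)$, each $u$ arises from at most $K^k$ elements of $\cX$.

In each coset of $L(x)$, label the vectors of size at most $Y$ by distinct elements of $[K]=\{1,\dots,K\}$. Put $\delta=yu$, and let $\sigma$ record the labels of the rows of $y$. On the $\gamma$ with good $x$ we obtain an injection
\begin{equation}\label{coord}
\gamma\mapsto(x,\delta,\sigma)\in\cX\times\Gamma_l(Z)\times[K]^l .
\end{equation}
For fixed $x$, the $j$-th block of $y$ and the $j$-th block of $(\delta,\sigma)$ determine each other. For large $K$ we have
\begin{equation}\label{sizes}
\#\Gamma_l(Z)\ll K^CY^{nl-n},\qquad K^{-C}U^{nl}\ll\#\cX\ll Y^{kn},
\end{equation}
the lower bound by injectivity and Lemma \ref{lem2}. In particular, the target of \eqref{coord} has $O(K^CY^{n^2-n})$ elements.

We shall regard $u$ as the unknown and $y$ as the coefficient matrix, an exchange familiar from work on random Diophantine equations such as \cite{BLS}. Let $\y$ run over the matrices in $\Z^{m\times n}$ with $|\y|\le Y$. For $\dd\in\Z^{m\times l}$ put
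$$R_{\dd}(\y)=\sum_{u\in\Z^{n\times l},\ \y u=\dd}W(u),\qquad W(u)=\exp(-\pi|u|_2^2/U^2).$$
Let $H\le Y$ be a sufficiently large parameter. If $\y\ne0$ has rank $\rho$ and $L(\y)$ has covolume $\Delta$, then $\Delta\ll Y^\rho$. We call $\y$ \emph{regular} if $\Delta\ge Y^\rho/H$. A matrix $\dd$ is \emph{$M$-free} if $b\dd\ne0$ for all integral row vectors $b$ with $0<|b|\le M$.

\begin{lemma}\label{lem3}
Let $0<|\dd|\le Z$.\\
{\rm (a)} We have $\sum_\y R_{\dd}(\y)\ll U^{nl}$, and the irregular $\y$ contribute $O(U^{nl}/H)$.\\
{\rm (b)} If $\dd$ is $H^3$-free, $\y$ is regular and $\y u=\dd$, then $\y$ has rank $m$, and $vu\ne0$ for all $v\in L(\y)$ with $0<|v|\le nHY$.\\
{\rm (c)} If $\dd$ is $H^3$-free and $|\Psi|\le1$, then
$$\sum_\y R_{\dd}(\y)\Psi(\y)\ll U^{nl}\Bigl(H^{-1}+H^C\sup_\chi|\E_\y\Psi(\y)\chi(\y)|\Bigr).$$
\end{lemma}

\textbf{Proof.} (a) The matrix $\y=0$ does not contribute. By Cramer's rule, $\y^\perp$ contains $n-\rho$ independent vectors of size $O(Y^m)$. So the non-zero vectors of its dual have length $\gg Y^{-m}\ge Y/U$. If $\y u=\dd$ has an integral solution and $u_*$ is the shortest real solution, Poisson summation in each column gives
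\begin{equation}\label{poisson}
R_{\dd}(\y)=\bigl(1+O(Y^{-1})\bigr)W(u_*)B(\y),\qquad B(\y):=(U^{n-\rho}/\Delta)^l.
\end{equation}
By \cite{Sc}, there are $O(V^n)$ primitive sublattices of $\Z^n$ of rank $\rho$ and covolume in $[V,2V]$. If such a lattice contains $\rho$ independent vectors of size at most $Y$, then it contains $O(Y^\rho/V)$ vectors of size at most $Y$. Hence the $\y$ of rank $\rho$ with $V\le\Delta\le2V$ contribute to $\sum B(\y)$ at most a constant times
\begin{equation}\label{dyadic}
V^n\Bigl(\frac{Y^\rho}{V}\Bigr)^m\Bigl(\frac{U^{n-\rho}}V\Bigr)^l=U^{nl}\Bigl(\frac{Y^n}{(UY)^l}\Bigr)^\rho\Bigl(\frac V{Y^\rho}\Bigr)^{n-3l}\ll U^{nl}\frac V{Y^\rho}.
\end{equation}
Now sum over dyadic $V$.

(b) Let $\y'$ consist of $\rho$ independent rows of $\y$, and let $v\in L(\y)$ with $|v|\le nHY$. In coordinates with respect to a basis of $L(\y)$, any $\rho$ of these $\rho+1$ vectors have determinant $\ll HY^\rho/\Delta\le H^2$. Cramer's rule gives an integral relation $av=b\y'$ with $a\ne0$ and $|a|,|b|\ll H^2$. If $v$ is a further row of $\y$, or if $v\ne0$ and $vu=0$, multiplication by $u$ produces a non-trivial relation of size $O(H^2)$ between the rows of $\dd$. This is impossible.

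(c) Let $\y$ have rank $m$. The index of $\y\Z^n$ in $\Z^m$ is $i(\y)=\vol(\y)/\Delta$, which is at most $C_1H$ for a constant $C_1$ if $\y$ is regular. There are $i(\y)^l$ matrices $\theta\in(\mathbb Q/\Z)^{l\times m}$ with $\theta\y=0$, each of order dividing $i(\y)$. The sum of $e({\rm tr}\,\theta\dd)$ over these is $i(\y)^l$ if $\y u=\dd$ has an integral solution, and $0$ otherwise.

Choose smooth functions $\psi_0,\psi$ with values in $[0,1]$. Let $\psi_0$ have compact support and equal $1$ for $|\xi|\le1$, and let $\psi$ vanish on $[0,1/2]$ and equal $1$ on $[1,\infty)$. For arbitrary $\y$ define
\begin{align*}
\tilde R(\y)&=\frac{U^{nl}}{(UY)^{ml}}\,w(\y/Y)\sum_{{\rm ord}\,\theta\le C_1H}e({\rm tr}\,\theta\dd)\,\mathbf 1_{\theta\y=0},\\
w(\xi)&=\frac{\psi_0(\xi)\psi(H\vol(\xi))}{\vol(\xi)^l}\exp\Bigl(-\pi\frac{{\rm tr}(\dd^\top(\xi\xi^\top)^{-1}\dd)}{(UY)^2}\Bigr).
\end{align*}
For regular $\y$ of rank $m$ we have $R_{\dd}-\tilde R\ll B/Y$ by \eqref{poisson}. For regular $\y$ of smaller rank both functions vanish, the first by (b). For irregular $\y$ both are $O(B)$. Thus \eqref{dyadic} gives $\sum_\y|R_{\dd}(\y)-\tilde R(\y)|\ll U^{nl}/H$.

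Since $|\dd|\ll UY$, the derivatives of $w$ of any fixed order are $O(H^C)$, so $\int|\hat w|\ll H^C$. There are $O(H^C)$ values of $\theta$, and each $\mathbf 1_{\theta\y=0}$ is an average of characters. Hence $\tilde R$ is an integral of characters against a measure of total variation $O(H^CU^{nl}Y^{-mn})$. This proves (c).

\section{Proof of the von Neumann inequality}

\subsection{Non-degeneracy of the cubes}
Let $\nu_{s,Z}$ be the uniform probability measure on $\Gamma_{l_s}(Z)$, the coordinates $z_1,\dots,z_s$ being the blocks. A sample of $\nu_{s,Z}^{[s]}$ consists of two copies of each block. We stack them into a matrix $\dd\in\Z^{2l_s\times l_s}$.

\begin{lemma}\label{lem4}
For every $s\ge1$ there is $0<\kappa<1$ such that $\dd$ is $Z^\kappa$-free with $\nu_{s,Z}^{[s]}$-probability $1-O(Z^{-\kappa})$.
\end{lemma}

\textbf{Proof.} For $s=1$ the sample consists of two independent elements of $\Gamma_2(Z)$. Given $v$ and $b\ne0$ in $\Z^2$, there are $O(|b|Z)$ matrices $\delta\in\Gamma_2(Z)$ with $b\delta=v$. To see this, assume that $b$ is primitive and complete it to $g\in\SL_2(\Z)$ with $|g|\le|b|$. Then $g\delta$ has first row $v$ and size $O(|b|Z)$. So a given relation of size at most $Z^\kappa$ has probability $O(Z^{\kappa-1})$, and $\kappa=1/6$ is admissible.

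Suppose that the lemma holds for $s$ with exponent $\kappa$. Let $n=l_{s+1}$, $\nu=\nu_{s+1,Y}$ and $H=Y^{\kappa/3}$, and use the notation of Section 3. The last block is $x$. A sample of $\nu^{[s]}$ is a pair $(\y,x)$. A sample $(\y,x^0,x^1)$ of $\nu^{[s+1]}$ arises by drawing $x$ twice, independently given $\y$.

Fix a non-trivial relation
$$b\y+b^0x^0+b^1x^1=0$$
with coefficients bounded by $H$. If $b^0=b^1=0$, it forces ${\rm rank}\,\y<m$. Otherwise we may assume $b^1\ne0$. Let $v(\y)$ be a most likely value of $b^1x$ given $\y$, so that $0<|v(\y)|\le nHY$. The probability of the relation is then at most the $\nu^{[s]}$-probability that $b^1x=v(\y)$. Wherever $v(\y)$ has not been defined, let it be a standard basis vector. By Lemma \ref{lem2}, in both cases the relation has probability at most $\nu^{[s]}(E)+O(K^{-c})$, where
$$E=\{(\y,x):x\in\cX,\text{ and either }{\rm rank}\,\y<m\text{ or }v(\y)u(x)=0\}.$$

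Condition $\nu$ on $x\in\cX$ and transport it by \eqref{coord}. Both operations commute with doubling the first $s$ blocks, where $z_0=x$. By \eqref{sizes}, the resulting measure is at most $O(K^C)$ times the uniform measure $\tilde\nu$ on the target. The measure $\tilde\nu^{[s]}$ is the product of $\nu_{s,Z}^{[s]}$ and the uniform measures on $\cX$ and $[K]^m$. Identifying $E$ with its image, we obtain from \eqref{sizes} that
\begin{equation}\label{tildeE}
\tilde\nu^{[s]}(E)\ll K^CU^{-nl}\,\E_{\dd}\,\#\mathcal P(\dd).
\end{equation}
Here $\dd$ has law $\nu^{[s]}_{s,Z}$, and $\mathcal P(\dd)$ is the set of $(\y,u)$ with $|u|\le U$ and $\y u=\dd$ such that ${\rm rank}\,\y<m$ or $v(\y)u=0$.

We always have $\#\mathcal P(\dd)\ll U^{nl}$ by Lemma \ref{lem3}(a). Since $Z\ge Y$, the matrix $\dd$ is $H^3$-free with probability $1-O(1/H)$. Assume that it is. The irregular $\y$ contribute $O(U^{nl}/H)$ pairs. If $\y$ is regular and occurs in $\mathcal P(\dd)$, then by Lemma \ref{lem3}(b) it has rank $m$ and $v(\y)\notin L(\y)$. Hence there is $h\in\y^\perp$ with $|h|\ll Y^m$ and $v(\y)h\ne0$.

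For $(\y,u)\in\mathcal P(\dd)$ and $0\le j\le Y$, add $jh$ to the first column of $u$. This gives solutions $u'$ of $\y u'=\dd$ of size $O(U)$. They are all distinct, because $v(\y)u'$ determines $j$. So $\y$ occurs in $O(R_{\dd}(\y)/Y)$ pairs, and altogether $\#\mathcal P(\dd)\ll U^{nl}/H$.

Thus \eqref{tildeE} is $O(K^C/H)$. By Lemma \ref{lem1}(b), our relation has probability $\ll K^C/H+K^{-c}$, which is $O(Y^{-c})$ if $K$ is a small power of $Y$. Summing over all relations of size at most $Y^{\kappa'}$, with $\kappa'>0$ small, completes the induction.

\subsection{Completion of the proof}
We return to Theorem \ref{thm4}. Taking real and imaginary parts does not increase $\|G\|_\square$, so we may assume that $G$ is real. For $u\in\Z^{n\times l}$ put
$$P(u)=\E_{\dd}\sum_{\y:\ \y u=\dd}\ \prod_{\omega\in\{0,1\}^s}G(y^\omega),$$
where $\dd$ has law $\nu_{s,Z}^{[s]}$ and the $y^\omega$ are formed from the $2s$ blocks of $\y$.

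Fix $x\in\cX$, and let $S_x$ be the sum of $G\Phi_1\cdots\Phi_s$ over the $\gamma\in\Gamma_n(Y)$ with this $x$. We use the coordinates $(\delta,\sigma)$, setting each function equal to zero if one of the labels on which it depends is unused. Then $\Phi_j$ is still independent of the $j$-th block. Lemma \ref{lem1}(a) for the uniform measure on $\Gamma_l(Z)\times[K]^l$ gives
$$|S_x|^{2^s}\le\bigl(K^l\#\Gamma_l(Z)\bigr)^{2^s}K^{-m}P(u(x)).$$
For an arbitrary $u$ we can label the vectors of size at most $Y$ in each fibre of $v\mapsto vu$ in the same way, using a larger set of labels. The last assertion of Lemma \ref{lem1}(a) then shows that $P(u)\ge0$ for \emph{all} $u$.

Let $S=\sum_{x\in\cX}S_x/\#\Gamma_n(Y)$. We apply H\"older's inequality and \eqref{sizes}, and extend the sum to all $u$ by positivity. This yields
$$|S|^{2^s}\ll\frac{K^C}{U^{nl}}\sum_uW(u)P(u)=\frac{K^C}{U^{nl}}\,\E_{\dd}\sum_\y R_{\dd}(\y)\prod_\omega G(y^\omega).$$
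Once the blocks with superscript $1$ are fixed, $G(y^\omega)$ is a $j$-cylinder in $y^{(0,\dots,0)}$ whenever $\omega_j=1$. Hence $|\E_\y\chi(\y)\prod_\omega G(y^\omega)|\le\|G\|_\square$ for every character $\chi$. For $H\le Y^{\kappa/3}$, Lemmas \ref{lem2}, \ref{lem3}(a),(c) and \ref{lem4} now bound the average in Theorem \ref{thm4} by
$$\ll K^{-c}+K^C\bigl(H^{-1}+H^C\|G\|_\square\bigr)^{2^{-s}}.$$
We may assume that $\|G\|_\square+1/Y$ is small. Take $H$ to be a small power of its reciprocal, and $K$ the integer part of a small power of $H$. This proves Theorem \ref{thm4}.

\section{Exponential sums}

From now on $n\ge n_0(d)$. We rescale the norm so that $|\gamma|\le\frac12\|\gamma\|$, write $\E_\gamma$ for the average over $\gamma\in\SL_n(\Z)$ with $\|\gamma\|\le Y$, and put $\cL=\log Y$. By \cite[Theorem 3.2 and Proposition 3.4]{NS} we have
\begin{equation}\label{NS}
\E_\gamma\mathbf 1_{\gamma\equiv g\,(q)}=\frac1{\#\SL_n(\Z/q\Z)}+O(Y^{-c}),\qquad\frac{\cN((1+\varepsilon)Y)}{\cN(Y)}=1+O(\varepsilon+Y^{-c}),
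\end{equation}
uniformly in $q\in\mathbb N$, $g\in\SL_n(\Z/q\Z)$ and $0<\varepsilon\le1$.

Choose $X\asymp Y^d$ such that $|f_\beta(\gamma)|\le X$ for all $\beta$ and all matrices with $|\gamma|\le Y$. For $g:\Z\to\mathbb C$ put
$$\eta(g)=\frac1X\sup_\theta\Bigl|\sum_{|N|\le X}g(N)e(\theta N)\Bigr|.$$
Let $T$ be the symmetric $d$-linear form with $T(h,\dots,h)=d!F(h)$. It has integral coefficients, and $\beta!f_\beta(\gamma)$ is the value of $T$ at the tuple containing each $\gamma_i$ exactly $\beta_i$ times. In particular, $f_\beta$ depends only on the rows in the support of $\beta$. Since $F$ is nonsingular, the cone $T(h_1,\dots,h_{d-1},\cdot)=0$ meets the diagonal only at the origin, so that
\begin{equation}\label{dim}
\dim\{(h_1,\dots,h_{d-1}):T(h_1,\dots,h_{d-1},\cdot)=0\}\le n(d-2).
\end{equation}
The same holds modulo every large prime.

\begin{lemma}\label{lem5}
Let $v_1,\dots,v_s$ be the rows in the support of $\alpha$, and let $J$ be the set of $\beta$ with the same support as $\alpha$. Suppose that $|g_\beta|\le1$, $|\phi_j|\le1$, and that $\phi_j$ does not depend on $v_j$. Then for every character $\chi$,
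$$\E_{|v_1|,\dots,|v_s|\le Y}\,\chi(v)\prod_{\beta\in J}g_\beta(f_\beta(v))\prod_{j=1}^s\phi_j(v)\ll\cL^C\eta(g_\alpha).$$
\end{lemma}

\textbf{Proof.} Let $r=\#J\le2^{d-1}$. By Fourier inversion, the left hand side is
$$\ll\eta(g_\alpha)X^r\int_{[0,1]^J}|S(\theta)|\,d\theta,\qquad S(\theta)=\E_v\,\chi(v)\,e\Bigl(\sum_{\beta\in J}\theta_\beta f_\beta(v)\Bigr)\prod_j\phi_j(v).$$
Fix $\beta\in J$. Apply Weyl differencing $\beta_j$ times in $v_j$ for $j<s$, and $\beta_s-1$ times in $v_s$. The first application of Cauchy--Schwarz in $v_j$ removes all copies of $\phi_j$, and the copies of $\phi_s$ do not involve $v_s$. After these $d-1$ steps, the only part of the phase that depends on $v_s$ is $\theta_\beta T(h_1,\dots,h_{d-1},v_s)$, and $v_s$ runs over a box. Hence $S(\theta)\ll M(\theta_\beta)$, where
$$M(\vartheta)^{2^{d-1}}=Y^{-nd}\sum_{|h_1|,\dots,|h_{d-1}|\le2Y}\ \prod_{i=1}^n\min\bigl(Y,\|\vartheta T(h,e_i)\|_{\R/\Z}^{-1}\bigr)$$
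and $e_1,\dots,e_n$ is the standard basis. The pigeonhole principle and Davenport's shrinking lemma \cite[proofs of Lemmas 2.2--2.4]{Bi} give, for $1\le R\le Y$,
$$M(\vartheta)^{2^{d-1}}\ll\frac{\cL^n}{R^{n(d-1)}}\#\bigl\{|h|\ll R:\|\vartheta T(h,e_i)\|_{\R/\Z}\le R^{d-1}Y^{-d}\text{ for all }i\bigr\}.$$

Let $\mathfrak M(R)$ be the set of $\vartheta\in[0,1]$ with $\|q\vartheta\|_{\R/\Z}\le R^{d-1}Y^{-d}$ for some $1\le q\le CR^{d-1}$. Its measure is $O(R^{2d-2}Y^{-d})$. Outside this set, only $h$ with $T(h,\cdot)=0$ are counted, and by \eqref{dim} there are $O(R^{n(d-2)})$ of those. As $n\ge2d\cdot4^{d-1}$, we conclude that $M^{1/r}\ll\cL^CR^{-2d}$ outside $\mathfrak M(R)$. Also $M\ll1$ everywhere. Summing over dyadic $R$ gives $\int_0^1M^{1/r}\ll\cL^CY^{-d}$. Since $S(\theta)\ll\prod_{\beta\in J}M(\theta_\beta)^{1/r}$, the lemma follows.

\begin{lemma}\label{lem6}
Let $|g_\beta|\le1$ for all $\beta$. Suppose that $g_\beta=1$ whenever the support of $\beta$ has more elements than that of $\alpha$. Then for every character $\chi$,
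$$\E_\gamma\,\chi(\gamma)\prod_\beta g_\beta(f_\beta(\gamma))\ll\cL^C\bigl(\eta(g_\alpha)+Y^{-1}\bigr)^c.$$
\end{lemma}

\textbf{Proof.} We first treat the average over $\Gamma_n(Y)$. Let $s\le d$ be the size of the support of $\alpha$. After an even permutation of the rows, this support meets each of the first $s$ blocks once. If the support of $\beta$ misses the $j$-th block, then $g_\beta\circ f_\beta$ is a $j$-cylinder. Every other non-trivial factor depends on exactly one row from each of these $s$ blocks and on no further rows.

Let $G(y)$ be the product of the latter factors and of the part of $\chi$ that depends on $y$. Fix the rows of $y$ outside the support of $\alpha$. Then each factor of $G$ with $\beta\notin J$ is independent of some $v_j$. Lemma \ref{lem5} gives $\|G\|_\square\ll\cL^C\eta(g_\alpha)$, and Theorem \ref{thm4} gives the required bound.

To pass to $\E_\gamma$, replace $\mathbf 1_{\|\gamma\|\le Y}$ by $\psi(\gamma/Y)$. Here $0\le\psi\le1$ equals $1$ on the unit ball, vanishes outside the ball of radius $1+\varepsilon$, and satisfies $\int|\hat\psi|\ll\varepsilon^{-C}$. By \eqref{NS} the error is $O(\varepsilon+Y^{-c})$. Expand $\psi$ into characters and let $\varepsilon$ be a small power of $\min(1,\eta(g_\alpha)+1/Y)$. This completes the proof.\\

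Taking for $g_\alpha$ the indicator function of a set $\mathcal E\subseteq\Z\cap[-X,X]$, and $g_\beta=1$ otherwise, we obtain
\begin{equation}\label{small}
\E_\gamma\mathbf 1_{f_\alpha(\gamma)\in\mathcal E}\ll\cL^C\bigl(\#\mathcal E/X+Y^{-1}\bigr)^c.
\end{equation}

\section{Prime coefficients}

\subsection{Replacing the von Mangoldt function}
We now prove Theorem \ref{thm1}. Extend $\Lambda$ to an even function with $\Lambda(0)=0$. As in \cite{HB} we compare it with
$$\Lambda_Q(N)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q(N),\qquad Q=\cL^A,$$
where $c_q$ is the Ramanujan sum and $A\ge1$ is fixed. Both functions are set equal to zero at non-integers. Clearly $|\Lambda_Q|\le Q$. The identity $c_q(N)=\sum_{r\mid(q,N)}r\mu(q/r)$ gives $\Lambda_Q(N)\ll\tau(N)(\log Q)^2$ for $N\ne0$. The Siegel--Walfisz theorem on the major arcs with denominator at most $Q$, and Vinogradov's estimate elsewhere \cite[Chapters 25, 26]{Da}, give the standard bound
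\begin{equation}\label{vino}
\eta\bigl((\Lambda-\Lambda_Q)(\cdot/a_\alpha)\bigr)\ll_A\cL^4Q^{-1/2}.
\end{equation}

Number the pairs $(f_\alpha,a_\alpha)$ as $(f_1,a_1),\dots,(f_t,a_t)$, in order of non-increasing size of support. We claim that there are $Q_j=\cL^{A_j}$ such that
\begin{equation}\label{Dj}
\E_\gamma\prod_{i<j}\Lambda_{Q_i}\Bigl(\frac{f_i(\gamma)}{a_i}\Bigr)\cdot(\Lambda-\Lambda_{Q_j})\Bigl(\frac{f_j(\gamma)}{a_j}\Bigr)\cdot\prod_{i>j}\Lambda\Bigl(\frac{f_i(\gamma)}{a_i}\Bigr)\ll\frac1\cL
\end{equation}
for $1\le j\le t$. Suppose that $A_1,\dots,A_{j-1}$ have been chosen, and write $Q=Q_j$. In what follows, the exponents $C$ may depend on $A_1,\dots,A_{j-1}$, but not on $A_j$.

The first product in \eqref{Dj} is a sum of $O(\cL^C)$ bounded functions of $\gamma$, each with period $O(\cL^C)$. So it is a combination of characters whose coefficients have absolute sum $O(\cL^C)$. Each factor of the last product is $O(\cL)$.

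Let $0<c_0<1$ be an admissible exponent $c$ in Lemma \ref{lem6} and \eqref{small}. Let $\mathcal E$ consist of $0$ and all $N$ with $0<|N|\le X$ and $\tau(N)>Q^{c_0/4}$. A high moment of the divisor function shows that $\#\mathcal E\ll X\cL^CQ^{-2/c_0}$. By \eqref{small}, the $\gamma$ with $f_j(\gamma)\in\mathcal E$ contribute $O(\cL^C/Q)$ to \eqref{Dj}.

Let $g(N)=(\Lambda-\Lambda_Q)(N/a_j)$ for $|N|\le X$, $N\notin\mathcal E$, and $g(N)=0$ otherwise. Then $g\ll\cL Q^{c_0/4}$, and $\eta(g)\ll\cL^CQ^{-1/2}$ by \eqref{vino}. We normalize and apply Lemma \ref{lem6} with $g_i=1$ for $i<j$. Our ordering ensures that its hypothesis holds. Thus the left hand side of \eqref{Dj} is $O(\cL^CQ^{-c_0/4})$, and the claim follows on taking $A_j$ large.

Summing \eqref{Dj} over $j$ and using \eqref{NS} for the periodic functions that remain, we obtain
\begin{equation}\label{main}
\E_\gamma\prod_i\Lambda\Bigl(\frac{f_i(\gamma)}{a_i}\Bigr)=\sum_{\substack{q_i\le Q_i\text{ squarefree}\\ (1\le i\le t)}}\ \prod_pS_p(\{i:p\mid q_i\})+o(1),
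\end{equation}
where by the Chinese remainder theorem
$$S_p(I)=\int_{\SL_n(\Z_p)}\prod_{i=1}^t\mathbf 1_{f_i(g)\in a_i\Z_p}\prod_{i\in I}\frac{1-p\mathbf 1_{f_i(g)\in pa_i\Z_p}}{p-1}\,dg .$$

\subsection{The singular series}
Let $p$ be large, so that $S_p(\emptyset)=1$. Let $\alpha\ne\beta$ and $a,b\in\mathbb F_p$ with $a\ne0$. Differencing $\alpha_i$ times in the $i$-th row annihilates $f_\beta$. So by \eqref{dim} modulo $p$,
$$\Bigl|\E_{g\in\mathbb F_p^{n\times n}}\,e\Bigl(\frac{af_\alpha(g)+bf_\beta(g)}p\Bigr)\Bigr|^{2^d}\le\E_{h_1,\dots,h_d}\,e\Bigl(\frac{aT(h_1,\dots,h_d)}p\Bigr)\ll p^{-n}.$$
Any $2d$ rows of a random element of $\SL_n(\mathbb F_p)$ are uniformly distributed among the linearly independent tuples, and these have density $1+O(p^{2d-n})$. Hence on $\SL_n(\mathbb F_p)$ each $f_\alpha$ vanishes with probability $1/p+O(p^{-2})$, and any two of them vanish together with probability $O(p^{-2})$. It follows that $S_p(I)\ll p^{-2}$ for $I\ne\emptyset$. The sum in \eqref{main} is therefore a truncation of an absolutely convergent series, and it tends to
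$$\prod_p\sum_IS_p(I)=\mathfrak S.$$
The local sets in Theorem \ref{thm1} are open, so $\mathfrak S>0$ if they are non-empty.

To remove the weights, apply \eqref{small} to the set of $N$ such that $|N|\le X\cL^{-A}$ or $|N/a_\alpha|$ is a proper prime power. For large $A$, the $\gamma$ with some $f_\alpha(\gamma)$ in the corresponding set have proportion $o(\cL^{-t})$. For all other $\gamma$, the product on the left of \eqref{main} is $(1+o(1))(d\cL)^t$ if every $f_\alpha(\gamma)/a_\alpha$ is prime, and zero otherwise. This gives the asymptotic formula.

Finally, an integral polynomial that is non-zero on $\SL_n$ vanishes on a proportion $O(1/p)$ of $\SL_n(\mathbb F_p)$. Apply \eqref{NS} with a prime modulus whose size is a small power of $Y$. It shows that the polynomial vanishes at only $O(Y^{-c}\cN(Y))$ points of the ball. Zariski density follows, and Theorem \ref{thm1} is proved.\\

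\textbf{Remark:} If $F$ is primitive and all $a_\alpha=1$, then only primes $p\le n+td$ can obstruct. Indeed, for larger $p$ each $f_\alpha$ is non-zero modulo $p$, as one sees by making all rows equal. So the polynomial $\det\cdot\prod f_\alpha$, of degree less than $p$, is non-zero at some matrix over $\mathbb F_p$, and we can rescale a row to get determinant $1$.

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}

For the \textbf{proof of Theorem \ref{thm2}}, recall that the positive definite integral matrices of determinant $D$ form finitely many classes $\{\gamma M\gamma^\top:\gamma\in\SL_n(\Z)\}$, each with finite stabilizer. For each class we apply Theorem \ref{thm1} with
$$F(x)=xMx^\top,\qquad\|\gamma\|=\max_iF(\gamma_i)^{1/2},\qquad Y=X^{1/2},$$
taking $a_\alpha=1$ for the square terms and $a_\alpha=2$ for the mixed terms. The numbers $f_\alpha(\gamma)/a_\alpha$ are the entries of $\gamma M\gamma^\top$, and they are all bounded by $X$ exactly when $\|\gamma\|\le Y$. This gives the asymptotic formula.

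The constant is positive if and only if some class has, modulo every prime, a basis whose Gram matrix has no zero entry. (Rescaling one vector gives the basis determinant $1$.) The determinant of a matrix with odd entries is divisible by $2^{n-1}$, so the stated condition is necessary.

Conversely, let $D=2^{n-1}D'$ and $M={\rm diag}(1,2,\dots,2,2D')$. For $p\ne3$ choose $b_i\in\mathbb F_p^\times$ with $1+b_i^2M_{ii}\ne0$ for $i\ge2$, and take the basis $e_1$, $e_1+b_ie_i$. Over $\mathbb F_3$ the forms ${\rm diag}(-1,-1)$ and ${\rm diag}(1,1)$ are equivalent, so $M$ is equivalent to ${\rm diag}(1,1,\pm1,m_4,\dots,m_n)$ with $m_i\in\{0,1\}$. For the upper sign the same construction works with $b_i=1$. For the lower sign, a comparison of determinants shows that the first three coordinates have a basis $v_1,v_2,v_3$ with Gram matrix
$$\begin{pmatrix}1&1&1\\1&1&-1\\1&-1&1\end{pmatrix},$$
and we complete it by the vectors $v_1+e_i$ for $i\ge4$.\\

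For the \textbf{proof of Theorem \ref{thm3}}, apply Lemma \ref{lem6} with $g_\beta=\lambda$ for $\beta\in I$ and $g_\beta=1$ otherwise, choosing $\alpha\in I$ with support of maximal size. Davenport's estimate \cite{Da2} and the identity $\lambda(N)=\sum_{r^2\mid N}\mu(N/r^2)$ give $\eta(\lambda)\ll_A\cL^{-A}$ for every $A$, and the theorem follows.

\end{document}
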